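\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ImH}{\operatorname{Im}}
\newcommand{\ReH}{\operatorname{Re}}
\newcommand{\hl}{\hat\lambda}

\title{Infinite-Time Bubble Towers under Yang--Mills Flow\\
on Every Closed Four-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_\infty$ be an $SU(2)$ Yang--Mills connection on a closed oriented
Riemannian four-manifold. Given finitely many points where its curvature is
non-zero, we construct a Yang--Mills flow which converges to $A_\infty$ away
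from these points and forms at each of them a tower of alternating instantons
and anti-instantons of any prescribed height. No symmetry, genericity or
non-degeneracy is assumed. We determine the rates: a tower of height $N$ makes
the curvature grow like an $N$-fold exponential. Hence every $SU(2)$-bundle
over every such manifold carries flows which blow up faster than any given
iterated exponential, and the parabolic gap theorem of Dayaprema and Waldron
on $\mathbb S^4$ is sharp in every charge.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $(M,g)$ be a closed, connected, oriented Riemannian four-manifold.
Connections on an $SU(2)$-bundle $P\to M$ evolve by Yang--Mills flow if
\begin{equation}\label{flow}
\partial_tA=-d_A^*F_A .
\end{equation}
The flow decreases $YM(A)=\frac12\int_M|F_A|^2$, which we normalise so that an
instanton of unit charge has energy $4\pi^2$. Following the work of Struwe
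\cite{Struwe}, Waldron \cite{W19} proved that smooth solutions exist for all
time. Along a sequence of times tending to infinity they converge to a
Yang--Mills connection, modulo gauge and away from finitely many points at which
bubbles may form \cite{Schlatter}. This paper concerns the converse problem:
which bubbling configurations are limits of the flow, and how fast are they
approached?

The examples known to us come from special settings. On K\"ahler surfaces the
bubbling of integrable connections is determined by the holomorphic structure
\cite{DasW}. There are equivariant examples on the ball \cite{SST,Wthesis} and
constructions on $\RR^4$ \cite{SWZ,SWZZ}. On the round $\mathbb S^4$, bubbling
was predicted by formal computations of Friedan \cite{Friedan} and, as recalled
in \cite{Tribe}, by an equivariant argument sketched in \cite{Wthesis}.

Recent theorems on $\mathbb S^4$ point the other way. Dayaprema and Waldron
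\cite{DW} proved smooth convergence to an instanton whenever
\begin{equation}\label{gap}
YM(A(0))<4\pi^2\bigl(|c_2(P)|+2\bigr).
\end{equation}
Waldron and Yin \cite{WY} showed that no sequence of Yang--Mills connections
degenerates into anti-self-dual instantons and a single self-dual instanton of
unit charge. Tribe \cite{Tribe} proved that all $SO(4)$-equivariant flows on
the trivial bundle converge, whatever their energy. He raised three questions.
Does convergence persist above the threshold \eqref{gap}? Can a compact
four-manifold support infinite-time bubbling which is not forced by the boundary
conditions of a symmetry reduction? How do the configurations realised by the
flow compare with those realised by sequences of critical points? We address
all three by a general construction.

\subsection{Outline of Results}

The mechanism is that a small instanton responds only to curvature of the
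opposite duality. In Section 2 we compute this response. We describe a bubble
by a centre, a scale $\lambda$ and a unit quaternion $w$, its \emph{twist}
relative to the surrounding field. To leading order the centre stays fixed and
\begin{equation}\label{model}
\frac{d}{dt}(\lambda w)=Q(\lambda w),
\end{equation}
where $Q$ is a symmetric trace-free endomorphism of $\HH$, linear in the
surrounding curvature. A non-zero field therefore always has a shrinking
direction. A bubble in turn provides a large field for a smaller bubble of the
opposite duality, so the process can be repeated. We glue together a
finite-dimensional family of initial conditions with this nested form.

In Section 3 we control the solution for as long as it keeps this form. The two
halves $F^\pm$ of the curvature satisfy separate heat equations, and either one
determines $\partial_tA$. At each scale we use the half which is small there.
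All estimates between the bubbles then follow from three scalar supersolutions,
and we never have to invert the linearised flow around the glued connection.

In Section 4 we choose the initial condition by a degree argument and prove the
main theorem, assuming a rigorous form of \eqref{model}. Section 5 proves that
law by a blow-up argument.

Our main result is the following. Duality $+$ means self-dual, and
$\log^{(N)}$, $\exp^{(N)}$ denote $N$-fold iterates.

\begin{theorem}\label{main}
Let $A_\infty$ be a Yang--Mills connection on an $SU(2)$-bundle
$P_\infty\to M$, and let $S\subset M$ be finite and non-empty. For each
$p\in S$ choose an integer $N=N(p)\ge1$ and a sign $\sigma=\sigma(p)$, and
suppose that $F^{-\sigma}_{A_\infty}(p)\neq0$. Then there are an $SU(2)$-bundle
$P$ and a smooth solution $A(t)$, $t\ge0$, of \eqref{flow} on $P$ with the
following behaviour as $t\to\infty$.
\begin{enumerate}
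\item[(i)] Modulo gauge, $A(t)\to A_\infty$ in $C^\infty_{loc}(M\setminus S)$,
and
\[
|F_{A(t)}|^2dV\rightharpoonup|F_{A_\infty}|^2dV+8\pi^2\sum_{p\in S}N(p)\delta_p .
\]
\item[(ii)] At each $p\in S$ there are scales
$1\gg\lambda_1(t)\gg\dots\gg\lambda_N(t)$. Rescaled about $p$ by $\lambda_j$,
the connection $A(t)$ converges modulo gauge in
$C^\infty_{loc}(\RR^4\setminus0)$ to the standard instanton of duality
$(-1)^{j-1}\sigma$. For $j=N$ the convergence holds on $\RR^4$.
\item[(iii)] With $\kappa(p)>0$ determined by $F^{-\sigma}_{A_\infty}(p)$ as in
\eqref{Q} below,
\[
\frac{\dot\lambda_1}{\lambda_1}\to-\kappa(p),\qquad
\lambda_{j-1}^2\,\frac{\dot\lambda_j}{\lambda_j}\to-4\quad(2\le j\le N),
\]
and $\log^{(N)}\sup_U|F_{A(t)}|\sim2\kappa(p)\,t$ on a small ball $U$ about $p$.
\end{enumerate}
The difference $c_2(P)-c_2(P_\infty)$ is the number of anti-self-dual bubbles
minus the number of self-dual bubbles. The initial energy may be taken
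arbitrarily close to $YM(A_\infty)+4\pi^2\sum_pN(p)$.
\end{theorem}

The connection $A_\infty$ may be reducible, degenerate or unstable. Two
consequences follow.

\begin{corollary}\label{every}
For every $(M,g)$, every $SU(2)$-bundle $P\to M$ and every $n\ge1$, there is a
smooth solution of \eqref{flow} on $P$ with
$\sup_M|F_{A(t)}|\ge\exp^{(n)}(t)$ for all large $t$.
\end{corollary}

\begin{corollary}\label{sphere}
Let $P$ be an $SU(2)$-bundle over the round $\mathbb S^4$, let $N\geq1$ be odd
and let $\delta>0$. There is a solution on $P$ with
\[
YM(A(0))<4\pi^2\bigl(|c_2(P)|+N+1\bigr)+\delta
\]
which forms a tower of height $N$ over an instanton. In particular, taking
$N=1$, the threshold \eqref{gap} is sharp for every $P$.
\end{corollary}

Every $SU(m)$-bundle over a four-manifold reduces to $SU(2)$, so both
corollaries also hold for $SU(m)$, $m\ge2$.

\subsection{Comparisons and Outlook}

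The closest earlier work is that of Sire, Wei and Zheng \cite{SWZ}, who apply
inner--outer gluing on $\RR^4$. They state the existence of a solution with one
exponentially shrinking bubble, and of an $SO(4)$-equivariant solution with a
second, doubly exponential scale. Our profiles and method are different, and we
use none of their results. Infinite-time towers for the energy-critical heat
equation were constructed in \cite{dPMW}.

For $N=1$ the limit in Corollary \ref{sphere} is one of the configurations
excluded in \cite{Yin,WY}. Thus the flow realises configurations which no
sequence of Yang--Mills connections does. The interaction which obstructs the
elliptic problem is what drives the parabolic one.

The dipole interaction behind \eqref{model} is classical \cite{CDG}, and Taubes
\cite{Tpath} used it to lower energy. Friedan \cite{Friedan} formally derived
the corresponding equations for an antipodal pair on $\mathbb S^4$. For that
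pair, \eqref{model} formally gives $\dot\lambda=(4(\ReH w)^2-1)\lambda^3$, in
agreement with him. Equivariance under $SO(4)$ forces $w=\pm1$, which is the
expanding direction, and the resulting rate $3\lambda^3$ appears in
\cite[\S4.1]{Tribe}. This explains why the convergence theorem of \cite{Tribe}
depends on its symmetry.

We also take several tools from earlier work. The separate treatment of $F^+$
and $F^-$ is due to Waldron \cite{W16}. The use of a refined Kato inequality on
necks goes back to R\aa de \cite{Rade}. The choice of initial data follows
Wa\.zewski's principle \cite{Waz}, used for multi-solitons in \cite{CMM}.

Some hypothesis on $F_{A_\infty}(p)$ is needed: by \cite{DW}, a flow on
$\mathbb S^4$ cannot converge to an anti-self-dual connection while forming
only anti-self-dual bubbles. We do not treat flat limits, bubbles of higher
charge or branching trees. Our initial data are specially chosen, and we do not
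know whether generic data of large energy on $\mathbb S^4$ converge smoothly.

\section{Geometric Setting}

\subsection{The Two Halves of the Curvature}

Smooth initial data give a smooth solution of \eqref{flow} for all time
\cite{W19}. On compact time intervals it depends continuously on the data in
$C^\infty$; see \cite{DW}. By the Bianchi identity and the Weitzenb\"ock
formula \cite[\S1]{W16}, each of $\Theta=F^+$ and $\Theta=F^-$ satisfies
\begin{equation}\label{split}
\partial_tA=-2d_A^*\Theta,\qquad
(\partial_t+\nabla^*\nabla)\Theta=\Theta\#\Theta+\mathrm{Rm}\#\Theta,
\end{equation}
where $\#$ denotes fixed bilinear maps. Write $\square=\partial_t-\Delta$ on
functions.

\begin{lemma}\label{scalar}
There is $C_0=C_0(g)$ such that, wherever the function being differentiated is
positive,
\begin{align}
\square|\Theta|&\le C_0(1+|\Theta|)|\Theta|,\label{i1}\\
\square|\nabla\Theta|&\le C_0(1+|F|)|\nabla\Theta|+C_0|\Theta|,\label{i2}\\
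\square|\Theta|^{2/3}&\le
C_0\bigl(1+|\Theta|+|\partial_tA|^2|\Theta|^{-2}\bigr)|\Theta|^{2/3}.\label{i3}
\end{align}
\end{lemma}

\begin{proof}
With $u=|\Theta|$, \eqref{split} gives
\begin{equation}\label{boch}
u\,\square u\le-\bigl(|\nabla\Theta|^2-|\nabla u|^2\bigr)+C(1+u)u^2,
\end{equation}
and \eqref{i1} follows from Kato's inequality. Commuting $\nabla$ with
$\partial_t+\nabla^*\nabla$ produces the terms $(F+\mathrm{Rm})\#\nabla\Theta$,
$\nabla\mathrm{Rm}\#\Theta$ and $d_A^*F\#\Theta$. Since
$|d_A^*F|\le C|\nabla\Theta|$, we obtain \eqref{i2}.

For \eqref{i3}, choose an orthonormal frame in which $\nabla u$ is a multiple
of the $0$th vector, and put $E_l=\Theta_{0l}$ for $l=1,2,3$. The first
equation in \eqref{split} gives
$\nabla_0E=\pm\operatorname{curl}E+O(|\partial_tA|)$, and
$|\operatorname{curl}E|^2\le2\sum_l|\nabla_lE|^2$. Hence
\[
|\nabla u|^2\le|\nabla_0\Theta|^2\le3\sum_{l}|\nabla_l\Theta|^2+C|\partial_tA|^2
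\le3\bigl(|\nabla\Theta|^2-|\nabla u|^2\bigr)+C|\partial_tA|^2 .
\]
Now use \eqref{boch} and
$\square u^{2/3}=\frac23u^{-4/3}\bigl(u\,\square u+\frac13|\nabla u|^2\bigr)$.
\end{proof}

We need the usual local derivative estimates in a form which is linear in
$\Theta$.

\begin{lemma}\label{local}
Let $s\le1$, and suppose that $|F|\le Ls^{-2}$ and $|\Theta|\le D$ on
$B_s(x)\times[\max(0,t-s^2),t]$. If $t\le s^2$, suppose also that
$|\nabla^kF|\le c_ks^{-2-k}$ and $|\nabla^k\Theta|\le c_kDs^{-k}$ on $B_s(x)$
at time $0$, for all $k$. Then at $(x,t)$,
\[
|\nabla^kF|\le C_ks^{-2-k},\qquad|\nabla^k\Theta|\le C_kDs^{-k},
\]
where $C_k$ depends only on $k$, $g$, $L$ and $c_0,\dots,c_k$.
\end{lemma}

\begin{proof}
Rescale to $s=1$. Differentiating \eqref{split} gives
\[
\square|\nabla^k\Theta|^2\le-2|\nabla^{k+1}\Theta|^2
+C|\nabla^k\Theta|\sum_{i=0}^k(1+|\nabla^iF|)|\nabla^{k-i}\Theta| ,
\]
and the same holds with $F$ in place of $\Theta$. Apply the maximum principle
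to $\varphi^2|\nabla^kF|^2+C|\nabla^{k-1}F|^2$, inductively on shrinking
cylinders. Here $\varphi$ is a cutoff, independent of time if $t\le1$. This
bounds the derivatives of $F$. The inequality for $\Theta$ is then homogeneous
with bounded coefficients, and the same argument applies to $\Theta/D$.
\end{proof}

\subsection{An Instanton in an External Field}

Identify $\RR^4$ with $\HH$, with basis $e_0=1,e_1,e_2,e_3$, and
$\mathfrak{su}(2)$ with $\ImH\HH$. The index $l$ always runs over $1,2,3$. The
standard anti-self-dual instanton is
\[
B=\frac{\ImH(\bar x\,dx)}{1+|x|^2},\qquad
(F_B)_{0l}=\frac{2e_l}{(1+|x|^2)^2}.
\]
Let $B_{y,\lambda}$ be its pullback by $x\mapsto(x-y)/\lambda$. Its density
$|F|^2$ is $\mathbf e_{y,\lambda}=48\lambda^4(\lambda^2+|x-y|^2)^{-4}$. An
anti-self-dual connection of finite energy on $\RR^4\setminus0$ extends to
$\mathbb S^4$ \cite{U1}, so $\int|F|^2\in8\pi^2\mathbb Z$. If this integral is
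$8\pi^2$, the connection is gauge equivalent to some $B_{y,\lambda}$
\cite{AHS}. The gauge transformation $x/|x|$ takes $B$ to the \emph{singular
gauge} $\ImH(x\,d\bar x)/(|x|^2(1+|x|^2))$.

The forms $\theta^l(X,Y)=\langle e_lX,Y\rangle$ are a basis of self-dual forms.
For $b\in\ImH\HH$, $q\in\HH$ and $c=(c_1,c_2,c_3)\in(\ImH\HH)^3$, put
\[
\phi_b=\frac{\bar xbx}{1+|x|^2},\qquad
v_q=\frac{2\ImH(\bar xq\,dx)}{(1+|x|^2)^2},\qquad
\Phi_c=\sum_l\phi_{c_l}\theta^l .
\]
In the singular gauge $\Phi_c=\frac{|x|^2}{1+|x|^2}\sum c_l\theta^l$, so
$\Phi_c$ is a self-dual field with value $c$ at infinity.

\begin{lemma}\label{response}
We have $\partial_\lambda B_{0,\lambda}|_{\lambda=1}=-v_1$, $d_B\phi_b=v_b$ and
$\nabla_B^*\nabla_B\Phi_c=0$. Moreover,
\begin{equation}\label{vq}
-2d_B^*\Phi_c=v_q=(\ReH q)\,v_1+d_B\phi_{\ImH q},
\qquad\text{where }q=-2\sum_lc_le_l .
\end{equation}
\end{lemma}

\begin{proof}
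The first identity is immediate. With $n=1+|x|^2$ we have
$nB=\bar x\,dx-\frac12dn=\frac12dn-d\bar x\,x$. Therefore
\[
[B,\phi_b]=n^{-2}\bigl(dn\,\bar xbx-|x|^2(d\bar x\,bx+\bar xb\,dx)\bigr),
\]
and adding $d\phi_b$ gives $n^{-2}(d\bar x\,bx+\bar xb\,dx)=v_b$.

By equivariance under right multiplication by unit quaternions, it suffices to
check $d_B^*v_b=0$ at real $x$. There the ordinary divergence of $v_b$ is
$-8x^2n^{-3}b$, and the commutator term is
$x^2n^{-3}\sum_l[e_l,[b,e_l]]=8x^2n^{-3}b$. Hence
$\nabla_B^*\nabla_B\Phi_c=0$. Finally,
$(d_B^*\Phi_c)(Y)=\sum_lv_{c_l}(e_lY)=\sum_lv_{c_le_l}(Y)$, which is
\eqref{vq}.
\end{proof}

\subsection{Scales, Centres and Twists}\label{params}

Fix the data of Theorem \ref{main}. After scaling the metric we may assume that
the balls $B_2(p)$, $p\in S$, are disjoint normal coordinate balls. The
constructions below are made at every $p\in S$, and we omit $p$ from the
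notation. Let $r=\min(\operatorname{dist}(\cdot,S),1)$.

The bubble at level $j\in\{1,\dots,N\}$ will have duality
$\sigma_j=(-1)^{j-1}\sigma$. Its large and small halves of curvature are
\[
\Omega_j=F^{\sigma_j},\qquad\omega_j=F^{-\sigma_j},
\]
so $\omega_j=\Omega_{j-1}$ for $j\ge2$. Fix oriented normal coordinates at $p$
with values in $\HH$. At level $j$ we use these coordinates if $\sigma_j=-$,
and their conjugates if $\sigma_j=+$. In the orientation of the level $j$
coordinates, $\Omega_j$ is thus always anti-self-dual.

The positive real axis is the same geodesic at all levels; we call it
\emph{the ray}. Along it, components $\Theta_{0l}$ refer to the parallel frame
which equals the level $j$ coordinate frame at $p$. These components change
sign from one level to the next.

\paragraph{Scales and centres.}
The five derivatives of $\mathbf e_{y,\lambda}$ at $(0,1)$ are linearly
independent on $\{1<|x|<2\}$. So we can choose
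$\psi\in C_c^\infty(\{1<|x|<2\};\RR^5)$ such that
$(y,\lambda)\mapsto\int\psi\,\mathbf e_{y,\lambda}$ is a local diffeomorphism
at $(0,1)$. The centre $x_j$ and scale $\lambda_j$ will be determined by
\begin{equation}\label{moment}
\int\psi\Bigl(\frac{x-x_j}{\lambda_j}\Bigr)|F|^2dV=\int\psi\,\mathbf e_{0,1}\,dx .
\end{equation}
Fix $\delta_0\in(0,8\pi^2)$ small enough for the following two properties.
First, if $\|\mathbf e_{y,\lambda}-\mathbf e_{0,1}\|_{L^1}\le\delta_0$ and
$\int\psi\,\mathbf e_{y,\lambda}=\int\psi\,\mathbf e_{0,1}$, then
$(y,\lambda)=(0,1)$. Second, suppose that $|F|^2dV$ is within $\delta_0$ of
$\mathbf e_{x_j,\lambda_j}dx$ in total variation on
$\{\lambda_j<|x-x_j|<2\lambda_j\}$. Then $\lambda_j$ times the derivative of
the left side of \eqref{moment} in $(x_j,\lambda_j)$ has a uniformly bounded
inverse.

In that case the implicit function theorem continues $(x_j,\lambda_j)$ smoothly
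along the flow. Since $\partial_tF=-2d_Ad_A^*\omega_j$, for
$|x_j|\le\lambda_j/10$ we get
\begin{equation}\label{speed}
|\dot x_j|+|\dot\lambda_j|\le
C\lambda_j^5\sup_{\lambda_j/2\le r\le3\lambda_j}|F|\,|\nabla^2\omega_j| .
\end{equation}
We set $\lambda_0=1$, $\lambda_{N+1}=0$, $y_0=0$ and
\[
y_j=x_j/\lambda_j,\qquad K_j=\lambda_{j-1}^{-2},\qquad
s_j=\sqrt{\lambda_j\lambda_{j+1}} .
\]
The number $K_j$ is the size of the field surrounding the $j$th bubble.

\paragraph{Twists.}
At the point $r=\lambda_j$ of the ray, consider the linear map
$\ImH\HH\to\operatorname{ad}P$ given by $e_l\mapsto(\Omega_j)_{0l}$. When the
connection is close to $B_{x_j,\lambda_j}$, the isometric factor $f_j$ of its
polar decomposition is a Lie algebra isomorphism. For $B_{x_j,\lambda_j}$
itself, in the flat metric, $f_j$ is the identity. A frame $f_0$ at $r=1$ will
be defined in \S\ref{body}. If $\mathcal P_j$ is parallel transport along the
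ray from $r=\lambda_{j-1}$ to $r=\lambda_j$, we define the unit quaternion
$w_j$, up to sign, by
\begin{equation}\label{twist}
\operatorname{Ad}_{w_j}=f_j^{-1}\mathcal P_jf_{j-1}.
\end{equation}

Fix an $A_\infty$-parallel trivialisation of $P_\infty$ along the ray. Put
$m^1_l=(F^{-\sigma}_{A_\infty})_{0l}(p)$ in the conventions of level $1$, and
$m^j_l=-2e_l$ for $j\ge2$. Define $Q_j:\HH\to\HH$ and $\kappa_j$ by
\begin{equation}\label{Q}
Q_jw=2\sum_le_l\,w\,m^j_l,\qquad
-\kappa_j=\min\operatorname{spec}Q_j,\qquad\kappa(p)=\kappa_1 .
\end{equation}
The nine maps $w\mapsto e_lwe_{l'}$ are symmetric, trace-free and linearly
independent. Hence $\kappa_1>0$; this is the only use of the hypothesis on
$F_{A_\infty}(p)$. For $j\ge2$ we have $Q_j=\operatorname{diag}(12,-4,-4,-4)$
and $\kappa_j=4$.

\subsection{Initial Conditions}\label{initial}

Write $d_\infty=d_{A_\infty}$. The Jacobi operator $H$ of $A_\infty$ on
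$\ker d_\infty^*$ is self-adjoint and bounded below, with discrete spectrum.
Let $X$ be the finite-dimensional sum of its eigenspaces with non-positive
eigenvalues. On the orthogonal complement of $X$ we have
$\langle Ha,a\rangle\ge c_H\|a\|_{W^{1,2}}^2$ for some $c_H>0$. Put
$\kappa_*=\frac12\min_S\kappa(p)$ and fix $\beta\in(0,\frac18)$ with
$\beta\kappa_*<c_H/2$. For a small number $\nu>0$ set
\[
\varepsilon(t)=\nu e^{-\kappa_*t},\qquad\rho=\varepsilon^{1/4},\qquad
\mu=\varepsilon^\beta,\qquad\hl_j=\nu^{50^{j-1}}\quad(1\le j\le N),
\]
with $\hl_0=1$ and $\hl_{N+1}=0$.

The initial condition depends on $z\in X$ with $\|z\|_{L^2}\le2\mu(0)$, and on
quaternions $\hat y_j,\hat w_j$ with $|\hat y_j|\le\frac1{20}$ and
$|\hat w_j|=1$. Let $A_0=A_\infty+z$, and let $A_j=B_{\hl_j\hat y_j,\hl_j}$ in
the level $j$ coordinates. Let $A_j^{\rm in}$ be the connection form of $A_j$
in the radial gauge about $p$ which agrees at $p$ with the given
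trivialisation. For $j\ge1$ let $A_j^{\rm out}$ be its form in the singular
gauge. For $\hl_j\le r\le\hl_{j-1}$,
\begin{equation}\label{forms}
|A_{j-1}^{\rm in}|\le C\hl_{j-1}^{-2}r,\qquad
|\partial^kA_{j-1}^{\rm in}|\le C_k\hl_{j-1}^{-1-k},\qquad
|\partial^kA_j^{\rm out}|\le C_k\hl_j^2r^{-3-k}.
\end{equation}
Fix a smooth $\chi:\RR\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. On $\hl_j\le r\le\hl_{j-1}$ put
\begin{equation}\label{glue}
A(0)=\chi\Bigl(\frac r{4\hl_j}\Bigr)\,\hat w_jA_{j-1}^{\rm in}\hat w_j^{-1}
+\Bigl(1-\chi\Bigl(\frac{8r}{\hl_{j-1}}\Bigr)\Bigr)A_j^{\rm out}.
\end{equation}
This is $A_j$ for $r\le4\hl_j$ and $A_{j-1}$ for $r\ge\hl_{j-1}/4$, in the
indicated gauges. Together with $A_0$ outside the unit balls and $A_N$ on
$r\le\hl_N$, these forms define a smooth connection. The parameters will range
over a contractible set, so we may regard all these connections as a continuous
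family on one bundle $P$.

\begin{lemma}\label{initlem}
There are constants $c_k$, independent of the parameters and of small $\nu$,
such that at $t=0$
\begin{align}
|\nabla^kF|&\le c_k\max(r,\hl_N)^{-k}
\Bigl(1+\sum_j\frac{\hl_j^2}{(r+\hl_j)^4}\Bigr)&&\text{on }M,\label{I1}\\
|\omega_j|&\le c_0\bigl(\hl_{j-1}^{-2}+\hl_{j+1}^2r^{-4}\bigr)
&&\text{for }\hl_{j+1}<r\le\hl_{j-1},\label{I2}\\
|\nabla^k\omega_j|&\le c_k\hl_{j-1}^{-2}r^{-k}
\bigl(\hl_j/r+r/\hl_{j-1}\bigr)
&&\text{for }\hl_j/4\le r\le\hl_{j-1},\ k\ge1.\label{I3}
\end{align}
Equation \eqref{moment} has a solution, continuous in the parameters, with
$\lambda_j=(1+o(1))\hl_j$ and $y_j=\hat y_j+o(1)$ as $\nu\to0$.
\end{lemma}

\begin{proof}
By \eqref{forms}, the curvature of \eqref{glue} is
\[
\hat w_jF_{A_{j-1}}\hat w_j^{-1}+F_{A_j}+O\bigl(\hl_{j-1}^{-2}\hl_j^2r^{-2}\bigr),
\]
and each derivative of the error costs a factor $r^{-1}$. The error contains the
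commutator term and both cutoff terms. The metric is Euclidean up to $O(r^2)$,
so $F_{A_j}^{-\sigma_j}=O(r^2|F_{A_j}|)$, with corresponding derivative bounds.
The three estimates follow. The connection is exactly $A_j$ on
$\hl_j/4\le r\le4\hl_j$, so the last claim follows from the implicit function
theorem.
\end{proof}

\section{A Priori Estimates}

\subsection{Towers}

Given the scales, put $\bar r=\max(r,\lambda_N)$ and
\[
W=\bar r^{-2}\max_{0\le j\le N}
\min\bigl(\bar r/\lambda_j,\ \lambda_j/\bar r\bigr)^{1/4},
\]
so that $1\le W\le\bar r^{-2}$. Using \eqref{I1}, fix $L\ge1$, independent of
$\nu$ and the parameters, such that
\begin{equation}\label{Lchoice}
|F_{A(0)}|\le\tfrac L2W,\qquad|F_{A_\infty}|\le\tfrac L2,\qquad
|F_{B_{y,1}}|\le\tfrac L2\min(1,|x|^{-9/4})\quad(|y|\le\tfrac1{10}).
\end{equation}
A solution starting from one of the connections of \S\ref{initial} is a
\emph{tower on $[0,T]$} if the centres and scales of Lemma \ref{initlem}
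continue as solutions of \eqref{moment} on $[0,T]$, and there
\begin{enumerate}
\item[(T1)] $\lambda_1\le2\varepsilon$, \ $\lambda_{j+1}\le\lambda_j^{40}$, \
$\lambda_j\le2\hl_j$ \ and \ $|y_j|\le\frac1{10}$;
\item[(T2)] $\displaystyle\int_{s_j\le r\le s_{j-1}}
\bigl|\,|F|^2dV-\mathbf e_{x_j,\lambda_j}dx\bigr|\le\delta_0$;
\item[(T3)] $|F|\le LW$ on $M$.
\end{enumerate}
For small $\nu$ these inequalities are strict at $t=0$. For (T2) this follows
from the proof of Lemma \ref{initlem} by rescaling and dominated convergence.

From now on $\nu$ is sufficiently small, and constants are independent of
$\nu$, $T$ and the parameters. A quantity is $o(1)$ if it tends to zero along
every sequence of towers and times for which $\varepsilon(t)\to0$. This covers
both $\nu\to0$, uniformly in time, and $t\to\infty$ for a fixed solution.

\begin{lemma}\label{crude}
A tower satisfies $|\frac d{dt}\lambda_j^2|\le C$ and
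$|\nabla^kF|\le C_k\bar r^{-2-k}$.
\end{lemma}

\begin{proof}
By (T3), $|F|\le Lr^{-2}$ at all times. Lemma \ref{local} and \eqref{I1} give
$|\nabla^kF|\le C_kr^{-2-k}$, and \eqref{speed} gives the first claim. In
particular $\lambda_j$ is nearly constant on time intervals of length
$c\lambda_j^2$ with $c$ small. So Lemma \ref{local} also applies on
$r\le\lambda_N$, with $s$ a small multiple of $\lambda_N$.
\end{proof}

\subsection{Supersolutions on the Necks}

\begin{proposition}\label{necks}
A tower satisfies, for $1\le j\le N$,
\begin{gather}
|\omega_j|\le CK_j+\lambda_j^2r^{-15/8}
\qquad\text{for }s_j<r\le\lambda_{j-1},\label{n1}\\
|\dot x_j|+|\dot\lambda_j|
+\lambda_j^3\sup_{\lambda_j/2\le r\le3\lambda_j}|\nabla^2\omega_j|
\le CK_j\lambda_j .\label{n2}
\end{gather}
Moreover, for $\lambda_j\le r\le\lambda_{j-1}$,
\begin{align}
r\bigl(|\partial_tA|+|\nabla\omega_j|\bigr)&\le
CK_j\bigl((\lambda_j/r)^{1/2}+(r/\lambda_{j-1})^{1/2}\bigr),\label{n3}\\
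r^2|F|&\le C\bigl((\lambda_j/r)^{1/2}+(r/\lambda_{j-1})^{3/2}\bigr).\label{n4}
\end{align}
\end{proposition}

\begin{proof}
We choose a large constant $R$, and then $\nu$ small in terms of $R$. On
$r\le1/R$ we have $\Delta r^2\ge7$ and
\begin{equation}\label{power}
-\Delta r^{-\gamma}\ge\tfrac12\gamma(2-\gamma)r^{-\gamma-2}
\qquad(\tfrac13\le\gamma\le\tfrac{15}8).
\end{equation}
In each step we compare a function $u$ with a positive function $\Psi$ on a
moving annulus. We check that $u<\Psi$ initially and on the boundary, and that
$\square u<\square\Psi$ at any interior point where $u=\Psi$. There is then no
first point of contact, so $u<\Psi$.

\emph{Step 1: the small half.} Let $T'\le T$ be maximal such that
\begin{equation}\label{boot}
|\dot\lambda_j|\le R^{15/8}K_j\lambda_j\qquad\text{on }[0,T']\text{ for all }j.
\end{equation}
This holds strictly at $t=0$, by \eqref{speed} and \eqref{I3}. For $t\le T'$
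and $s_j\le r\le\lambda_{j-1}/R$, compare $|\omega_j|$ with
\[
\Psi=LR^{7/4}K_j\bigl(3-R^2K_jr^2\bigr)+\lambda_j^2r^{-15/8}.
\]
On the outer boundary, (T3) gives $|\omega_j|\le LR^{7/4}K_j<\Psi$. On the
inner boundary, for $j<N$, it gives
\[
|\omega_j|\le L\lambda_j^{-1/4}s_j^{-7/4}<\lambda_j^2s_j^{-15/8},
\]
because $s_j\le\lambda_j^{20}$. For $j=N$ we have $\Psi\to\infty$ as $r\to0$.
The initial inequality follows from \eqref{I2}, since
$\lambda_{j+1}^2r^{-17/8}\le\lambda_j^{-2}s_j^{15/8}\ll\lambda_j^2$ for
$r\ge s_j$.

We have $\dot K_1=0$, and for $j\ge2$ \eqref{boot} gives
$|\dot K_j|\le2R^{15/8}K_{j-1}K_j\le K_j^2$. It also gives
$|\partial_t\lambda_j^2|\le2R^{-1/8}r^{-2}\lambda_j^2$ on the annulus. Thus
\[
\square\Psi\ge6LR^{15/4}K_j^2+\tfrac1{20}\lambda_j^2r^{-31/8}
>4C_0\bigl(9L^2R^{7/2}K_j^2+\lambda_j^4r^{-15/4}\bigr)\ge C_0(1+\Psi)\Psi .
\]
By \eqref{i1}, $|\omega_j|<\Psi$.

In particular $|\omega_j|\le4LR^{7/4}K_j$ on
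$\lambda_j/8\le r\le\lambda_{j-1}/R$. Apply Lemma \ref{local} with $s$ a small
multiple of $\lambda_j$, using Lemma \ref{crude} and \eqref{I3}, and then apply
\eqref{speed}. The left side of \eqref{n2} is at most $C'R^{7/4}K_j\lambda_j$,
where $C'$ does not depend on $R$. For large $R$ this improves \eqref{boot}, so
$T'=T$. We have proved \eqref{n2}, and \eqref{n1} follows on using (T3) for
$r\ge\lambda_{j-1}/R$.

\emph{Step 2: its derivative.} We now work on the neck
$R\lambda_j\le r\le\lambda_{j-1}/R$. Let $\Psi$ be a positive combination of
monomials $\lambda_j^{\gamma_1}\lambda_{j-1}^{\gamma_2}r^{-\gamma}$ with
$\frac13\le\gamma\le\frac53$ and $|\gamma_1|+|\gamma_2|\le3$. By \eqref{boot},
$|\partial_t\Psi|\le3R^{-1/8}r^{-2}\Psi$. By (T3), $r^2|F|\le LR^{-1/4}$. So
for large $R$, \eqref{power} gives
\begin{equation}\label{super}
\square\Psi\ge\frac{\Psi}{4r^2},\qquad C_0(1+|F|)\le\frac1{10r^2}.
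\end{equation}
We now fix $R$, and allow constants to depend on it.

Estimate \eqref{n3} holds on $\lambda_j\le r\le R\lambda_j$ by Step 1 and Lemma
\ref{local}. It holds on $\lambda_{j-1}/R\le r\le\lambda_{j-1}$ by Lemma
\ref{crude}, and at $t=0$ by \eqref{I3}. On the neck, compare
$|\nabla\omega_j|$ with
\[
\Psi=DK_j\bigl(\lambda_j^{1/2}r^{-3/2}+\lambda_{j-1}^{-1/2}r^{-1/2}\bigr).
\]
For a large constant $D$ the boundary and initial inequalities hold, and
$C_0|\omega_j|\le CK_j\le\Psi/(10r^2)$. Now \eqref{i2} and \eqref{super} give
$|\nabla\omega_j|<\Psi$. With \eqref{split} this proves \eqref{n3}.

\emph{Step 3: the large half.} On the same neck, compare $|\Omega_j|^{2/3}$
with
\[
\Psi=D'\bigl(\lambda_j^{1/3}r^{-5/3}+\lambda_{j-1}^{-1}r^{-1/3}\bigr).
\]
For large $D'$ the boundary and initial inequalities follow from (T3) and
\eqref{I1}. At a point of contact $|\Omega_j|=\Psi^{3/2}\ge D'^{3/2}K_j$, while
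$|\partial_tA|\le CK_j/r$ by \eqref{n3}. Hence
$C_0|\partial_tA|^2|\Omega_j|^{-2}\le1/(10r^2)$ there if $D'$ is large. By
\eqref{i3} and \eqref{super}, $|\Omega_j|<\Psi^{3/2}$. With \eqref{n1} this
gives \eqref{n4} on the neck. On the rest of
$\lambda_j\le r\le\lambda_{j-1}$ it follows from (T3).
\end{proof}

\subsection{The Bubbles}

\begin{lemma}\label{bubbles}
Consider a sequence of towers and times with $\varepsilon\to0$ and $y_j\to y$.
Rescaled about $p$ by $\lambda_j$, the connections converge modulo gauge to
$B_{y,1}$ in $C^\infty_{loc}(\RR^4\setminus0)$, and on $\RR^4$ if $j=N$. The
integral in \textup{(T2)} is $o(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{crude} and Uhlenbeck's compactness theorem \cite{U2}, every
subsequence has a further subsequence which converges smoothly. The limit is
anti-self-dual, since $\lambda_j^2|\omega_j|\to0$ on rescaled compact annuli by
\eqref{n1}. By (T3), the rescaled densities on $s_j\le r\le s_{j-1}$ are bounded
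by the integrable function $C|x|^{-4}\min(|x|,|x|^{-1})^{1/2}$, so they converge
in $L^1$. By (T2) the limiting density is within $\delta_0<8\pi^2$ of
$\mathbf e_{y,1}$. The limit therefore has unit charge, and is some
$B_{y',\lambda'}$. By \eqref{moment} and the choice of $\delta_0$ we have
$(y',\lambda')=(y,1)$.
\end{proof}

\subsection{The Body}\label{body}

To compare a tower with $A_\infty$ we cut out its bubbles at radius $\rho(t)$.
Since $\lambda_1\le2\rho^4$, Proposition \ref{necks} with $j=1$, Lemma
\ref{local} and \eqref{I1} give
\begin{equation}\label{outer}
|F|+|\partial_tA|\le Cr^{-1/2}\quad(r\ge\rho/2),\qquad
|\nabla^kF|\le C_k\rho^{-1/2-k}\quad(\rho\le r\le2\rho).
\end{equation}
Identify the sphere $r=\rho$ with the round unit sphere. The connection has
curvature $O(\rho^{3/2})$ there. It therefore has a Coulomb gauge in which it
is small \cite{U1}. This gauge is unique up to a constant and can be chosen to
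depend smoothly on the connection. Extend it radially to $\rho\le r\le2\rho$,
and call the resulting connection form $\alpha$. Then
$|\partial^k\alpha|\le C_k\rho^{1/2-k}$.

As the gauge depends on time, $\partial_t\alpha=\partial_tA+d_\alpha\alpha_0$
for an $\mathfrak{su}(2)$-valued function $\alpha_0$. Choose the constant so
that $\alpha_0$ has mean zero on the sphere. Differentiating the Coulomb
condition gives $d^*d_\alpha\alpha_0=-d^*E$ on the unit sphere, where
$|E|\le C\rho(|\partial_tA|+|\dot\rho||F|)\le C\rho^{1/2}$. The $W^{1,6}$
estimate for this equation, together with the radial condition
$\partial_r\alpha_0=-\partial_tA(\partial_r)$, gives
$|\alpha_0|\le C\rho^{1/2}$ on the annulus.

Regard $A$ as a connection over $M\times[0,T]$. Replace
$\alpha+\alpha_0\,dt$ by $\chi(r/\rho)(\alpha+\alpha_0\,dt)$ and extend by the
product connection over $r\le\rho$. Call the time slices of the result
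$\tilde A(t)$, and call its curvature $F_{\tilde A}+dt\wedge V$. Then
$\tilde A=A$ and $V=\partial_tA$ for $r\ge2\rho$, while for $r\le2\rho$
\[
V=\chi\,\partial_tA+(\partial_t\chi)\alpha-\alpha_0\,d\chi
+(\chi-\chi^2)[\alpha,\alpha_0],\qquad
|d_{\tilde A}^*F_{\tilde A}|\le C\rho^{-3/2}.
\]
As $\beta<\frac18$, it follows that on $M$
\begin{equation}\label{filled}
|F_{\tilde A}|+|V|\le Cr^{-1/2},\qquad
\|V+d_{\tilde A}^*F_{\tilde A}\|_{L^2}\le C\rho^{1/2}=o(\mu).
\end{equation}

Next we put $\tilde A$ in Coulomb gauge relative to $A_\infty$. At $t=0$, the
form \eqref{glue} satisfies $|\partial^kA|\le C_k\rho^{1-k}$ on
$\rho\le r\le2\rho$. So the gauge above may be taken to differ from that of
\eqref{glue} by the exponential of a function with $k$th derivatives
$O(\rho^{2-k})$. Cutting off this function identifies the new bundle with
$P_\infty$, in such a way that
$\|\tilde A(0)-A_\infty-z\|_{W^{1,6}}\le C\rho^{2/3}$. The implicit function
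theorem \cite[\S2.3]{DK} gives a gauge transformation, $o(1)$-close to the
identity and continuous in the parameters, which takes $\tilde A(0)$ to
$A_\infty+a(0)$ with
\begin{equation}\label{a0}
d_\infty^*a(0)=0,\qquad\|a(0)-z\|_{W^{1,6}}\le C\rho^{2/3}=o(\mu).
\end{equation}
We continue this identification in time so that the connection over
$M\times[0,T]$ becomes $A_\infty+a+\xi\,dt$, where
\begin{equation}\label{aeq}
\partial_ta=V+d_{A_\infty+a}\xi,\qquad
d_\infty^*d_{A_\infty+a}\xi=-d_\infty^*V,\qquad\xi\perp\ker d_\infty .
\end{equation}
There is $\delta_1>0$ such that the last two conditions determine $\xi$
whenever $\|a\|_{W^{1,6}}\le2\delta_1$, and then
$\|\xi\|_{L^\infty}\le C\|\xi\|_{W^{1,6}}\le C\|V\|_{L^6}$. In this range the
identification solves an ordinary differential equation in the $W^{2,6}$ gauge
group. It is therefore unique and continuous in the parameters, and it
preserves $d_\infty^*a=0$.

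We say that a tower is \emph{over $A_\infty$} if, throughout $[0,T]$,
\begin{enumerate}
\item[(T4)] $\|a\|_{W^{1,6}}\le\delta_1$ \ and \ $\|a\|_{L^2}\le4\mu$.
\end{enumerate}
These inequalities are strict at $t=0$. Write $a=a'+a''$, where $a'\in X$ and
$a''\perp X$.

\begin{lemma}\label{bodylem}
For towers over $A_\infty$, as $\varepsilon\to0$, we have $a\to0$ in $W^{1,6}$
and in $C^\infty_{loc}(M\setminus S)$, and $\|\xi\|_{L^\infty}\to0$. Moreover,
\begin{equation}\label{bodyode}
\frac12\frac d{dt}\|a'\|_{L^2}^2\ge-o(\mu^2),\qquad
\frac12\frac d{dt}\|a''\|_{L^2}^2\le-\frac{c_H}2\|a''\|_{L^2}^2+o(\mu^2),
\end{equation}
and $|F|\le(\frac12+o(1))LW$ on $M$.
\end{lemma}

\begin{proof}
By (T4) and interpolation, $a\to0$ uniformly. Away from $S$, Lemma \ref{crude}
and $d_\infty^*a=0$ bound all derivatives of $a$. So $a\to0$ smoothly there,
and $V\to0$ there because $A_\infty$ is Yang--Mills. As $r^{-1/2}\in L^6$,
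\eqref{filled} and dominated convergence give $V\to0$ and
$F_{A_\infty+a}\to F_{A_\infty}$ in $L^6$. Hence $\xi\to0$ uniformly, and
$a\to0$ in $W^{1,6}$ by the elliptic estimate for $(d_\infty,d_\infty^*)$.

By \eqref{filled} and \eqref{aeq},
\[
\partial_ta=-Ha+d_\infty\xi+O(|a||\nabla a|)+h,\qquad\|h\|_{L^2}=o(\mu),
\]
where $h$ includes $[a,\xi]$ and the cubic terms. Pair this with $a'$ and with
$a''$; both are orthogonal to $d_\infty\xi$. In the first case
$-\langle Ha',a'\rangle\ge0$, and the quadratic term contributes at most
$C\|a'\|_{L^\infty}\|a\|_{L^2}\|\nabla a\|_{L^2}=o(\mu^2)$. In the second case
it contributes at most
\[
C\|a\|_{L^\infty}\|\nabla a\|_{L^2}\|a''\|_{L^2}
\le o(1)\bigl(\|a''\|_{W^{1,2}}^2+\mu^2\bigr).
\]
This proves \eqref{bodyode}.

For the last claim, take any sequence of points and pass to a subsequence. If
the points stay away from $S$, use $a\to0$ and \eqref{Lchoice}. If
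$\bar r/\lambda_j$ converges in $(0,\infty)$ for some $j\ge1$, use Lemma
\ref{bubbles} and \eqref{Lchoice}. Otherwise
$\lambda_j\ll r\ll\lambda_{j-1}$ for some $j$, and $|F|/W\to0$ by \eqref{n4}.
\end{proof}

Let $f_0$ be the frame at the point $r=1$ of the ray which corresponds, under
the identification above, to the fixed trivialisation of $P_\infty$. By Lemma
\ref{bubbles} the frames $f_1,\dots,f_N$ are also defined, so \eqref{twist}
defines the twists of a tower over $A_\infty$.

At $t=0$, the radial component of \eqref{glue} along the ray is
$O(|\hat y_j|\hl_j^2r^{-3})$. In the gauge \eqref{glue} we have
$f_j=\mathrm{id}+O(|\hat y_j|)+o(1)$ and
$f_{j-1}=\operatorname{Ad}_{\hat w_j}+O(|\hat y_{j-1}|)+o(1)$, with
$\hat y_0=0$. The $\hat y_j$ will be small, and we fix the sign of $w_j$ by
continuity from
\begin{equation}\label{w0}
w_j(0)=\hat w_j+O\bigl(|\hat y_j|+|\hat y_{j-1}|\bigr)+o(1).
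\end{equation}

\section{Asymptotics modulo the Law of Motion}

\subsection{Transverse Exit}

The following rigorous form of \eqref{model} is proved in Section 5. A bubble
needs a short time to adjust to its surroundings, so we put
$\ell_j=\hl_j\hl_{j-1}$. Note that $\hl_j^2\ll\ell_j\ll\hl_{j-1}^2$.

\begin{theorem}\label{law}
A tower over $A_\infty$ satisfies $|\dot y_j|+|\dot w_j|\le CK_j$ at all times.
For $t\ge\ell_j$ it satisfies $\dot x_j=o(K_j\lambda_j)$ and
\begin{align}
\dot\lambda_j/\lambda_j&=K_j\bigl(\langle Q_jw_j,w_j\rangle+\mathcal E\bigr),
\label{law1}\\
\dot w_j&=K_j\bigl(Q_jw_j-\langle Q_jw_j,w_j\rangle w_j+\mathcal E\bigr),
\label{law2}
\end{align}
where each error obeys $|\mathcal E|\le C(|y_j|+|y_{j-1}|)+o(1)$.
\end{theorem}

Let $\Pi_j$ be the orthogonal projection onto $\ker(Q_j+\kappa_j)^\perp$. There
is $c>0$ such that, for $|w|=1$ and $|\Pi_jw|\le\frac12$,
\begin{equation}\label{repel}
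\bigl\langle Q_jw-\langle Q_jw,w\rangle w,\ \Pi_jw\bigr\rangle
=\langle(Q_j+\kappa_j)w,w\rangle\bigl(1-|\Pi_jw|^2\bigr)\ge c|\Pi_jw|^2 .
\end{equation}
Choose $\eta_1\in(0,\frac1{10})$ so that
$\langle Q_jw,w\rangle\le-\frac34\kappa_j$ whenever $|w|=1$ and
$|\Pi_jw|\le2\eta_1$. Then choose $\eta_2\ll\eta_1^2$, and finally $\nu$ small.

With $h_j(t)=1+e^{-t/\ell_j}$, collect the unstable coordinates in the vector
\[
Z(t)=\Bigl(\frac{a'}\mu,\ \Bigl(\frac{y_j}{\eta_2h_j},\
\frac{\Pi_jw_j}{\eta_1h_j}\Bigr)_{p,j}\Bigr)\in
\mathcal Z:=X\oplus\bigoplus_{p,j}(\HH\oplus\Pi_j\HH).
\]
The norm on $\mathcal Z$ is the maximum of the norms of the components, with
the $L^2$ norm on $X$. Fix unit vectors $w_j^*\in\ker(Q_j+\kappa_j)$. To
$\zeta=(\zeta_0,(\zeta_j',\zeta_j''))\in\mathcal Z$ with $\|\zeta\|\le2$ we
associate the initial condition with parameters
\[
z=\mu(0)\zeta_0,\qquad\hat y_j=2\eta_2\zeta_j',\qquad
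\hat w_j=2\eta_1\zeta_j''+\bigl(1-4\eta_1^2|\zeta_j''|^2\bigr)^{1/2}w_j^* .
\]
By Lemma \ref{initlem}, \eqref{a0} and \eqref{w0},
\begin{equation}\label{Z0}
\|Z(0)-\zeta\|\le C\eta_2/\eta_1+o(1)\le\tfrac12 .
\end{equation}

\begin{lemma}\label{exit}
Suppose that the solution is a tower over $A_\infty$ on $[0,T]$, with
$\|Z\|\le1$ there. Then all the inequalities in \textup{(T1)--(T4)} are strict
on $[0,T]$. If a component of $Z$ has norm $1$ at some time in $[0,T]$, then
its norm has positive derivative at that time.
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $\nu\to0$. Lemmas \ref{bubbles} and
\ref{bodylem} improve (T2), (T3) and the first part of (T4). We have
$\|a''(0)\|_{L^2}<\mu(0)$ by \eqref{a0}. At a time when $\|a''\|_{L^2}=\mu$,
\eqref{bodyode} gives
\[
\frac12\frac d{dt}\frac{\|a''\|_{L^2}^2}{\mu^2}
\le-\frac{c_H}2+\beta\kappa_*+o(1)<0 .
\]
So $\|a''\|_{L^2}\le\mu$ throughout, and $\|a\|_{L^2}\le2\mu$.

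For (T1), note first that $|y_j|\le2\eta_2$. For $t\le\ell_j$, Lemma
\ref{crude} gives $\lambda_{j-1}=(1+o(1))\hl_{j-1}$. Hence $K_j\ell_j=o(1)$,
and $\lambda_j=(1+o(1))\hl_j$ by \eqref{n2}. For $t\ge\ell_j$, \eqref{law1}
gives
\begin{equation}\label{shrink}
\dot\lambda_j/\lambda_j\le-\tfrac12\kappa_jK_j .
\end{equation}
Therefore $\lambda_j\le(1+o(1))\hl_j$ and $\lambda_1\le(1+o(1))\varepsilon$ at
all times. For $j\ge2$ the ratio $\lambda_j/\lambda_{j-1}^{40}$ is $o(1)$ up to
time $\ell_j$. Afterwards its logarithmic derivative is at most
$-2K_j+CK_{j-1}<0$. This improves (T1).

Now suppose that a component of $Z$ has norm $1$. For $a'/\mu$,
\eqref{bodyode} shows that the derivative of the norm is at least
$\beta\kappa_*-o(1)>0$. For a level $j$ component and $t\le\ell_j$, we have
$-\dot h_j/h_j\ge1/(6\ell_j)$. This dominates the logarithmic derivative of
$|y_j|$ or $|\Pi_jw_j|$, which is $O(K_j/\eta_2)=o(1/\ell_j)$. For
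$t\ge\ell_j$, use
$\dot y_j=\dot x_j/\lambda_j-(\dot\lambda_j/\lambda_j)y_j$ together with
Theorem \ref{law}, \eqref{repel} and \eqref{shrink}. They give
\begin{align}
\tfrac12\tfrac d{dt}|y_j|^2&\ge K_j\bigl(\tfrac12\kappa_j|y_j|^2-o(1)\bigr),
\label{yout}\\
\tfrac12\tfrac d{dt}|\Pi_jw_j|^2&\ge
K_j\bigl(c|\Pi_jw_j|^2-C(|y_j|+|y_{j-1}|)-o(1)\bigr).\label{wout}
\end{align}
The right sides are positive when $|y_j|\ge\eta_2$ and when
$|\Pi_jw_j|\ge\eta_1$, respectively. Since $h_j$ is decreasing, the claim
follows.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{main}]
For $\|\zeta\|\le2$, put $T(\zeta)=0$ if $\|Z(0)\|\ge1$. Otherwise let
$T(\zeta)$ be the supremum of the times $T$ such that the solution is a tower
over $A_\infty$ on $[0,T]$ with $\|Z\|<1$ there. Suppose for a contradiction
that $T(\zeta)<\infty$ for every $\zeta$.

We claim that $\zeta\mapsto Z(T(\zeta))$ is continuous. This is clear near a
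point where $\|Z(0)\|>1$, so assume $\|Z(0)\|\le1$. By \eqref{n2} and induction
on $j$, the scales are bounded below on $[0,T(\zeta))$, and the centres and
scales are Lipschitz there. Hence the solution is a tower over $A_\infty$ on
the closed interval. By Lemma \ref{exit}, (T1)--(T4) hold strictly for a little
longer. It follows that $\|Z(T(\zeta))\|=1$ and, by the same lemma, that
$\|Z\|>1$ immediately afterwards. By continuous dependence, all nearby
parameters give towers over $A_\infty$ on this longer interval, with $Z$
jointly continuous. Their first times with $\|Z\|\ge1$ are therefore close to
$T(\zeta)$, which proves the claim.

Thus $\zeta\mapsto Z(T(\zeta))$ maps the ball $\{\|\zeta\|\le2\}$ continuously
into $\mathcal Z\setminus0$. On the boundary of the ball, \eqref{Z0} shows that
$T(\zeta)=0$ and that the map is within $\frac12$ of the identity. Its Brouwer
degree is therefore one, which is a contradiction.

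So some solution is a tower over $A_\infty$ with $\|Z\|<1$ for all time. For
this solution \eqref{yout} and \eqref{wout} hold with $o(1)\to0$ as
$t\to\infty$, by Theorem \ref{law}. If $|y_j|\ge\delta>0$ at arbitrarily late
times, then \eqref{yout} and $K_j\ge1$ would make $|y_j|$ unbounded. Hence
$y_j\to0$ for all $j$. The same argument applied to \eqref{wout} gives
$\Pi_jw_j\to0$. Now \eqref{law1} becomes
\begin{equation}\label{rates}
\dot\lambda_j/\lambda_j=-(\kappa_j+o(1))K_j ,
\end{equation}
which gives the two limits in (iii).

For $j\ge2$, \eqref{rates} gives
$\frac d{dt}(K_j/K_{j-1})\sim2\kappa_{j-1}K_j$ and
$\log K_{j-1}=o(\log K_j)$. By l'H\^opital's rule, $\log\lambda_j^{-2}$ is
asymptotic to a positive multiple of $K_j/K_{j-1}$. Thus
$\log\log\lambda_j^{-2}\sim\log\lambda_{j-1}^{-2}$. Since
$\log\lambda_1^{-2}\sim2\kappa(p)t$, induction gives
$\log^{(N)}\lambda_N^{-2}\sim2\kappa(p)t$. By (T3) and Lemma \ref{bubbles},
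$\sup_U|F|$ is comparable to $\lambda_N^{-2}$. This completes (iii).

Part (ii) is Lemma \ref{bubbles}, and the smooth convergence in (i) is Lemma
\ref{bodylem}. By Lemma \ref{bubbles}, the integral of $|F|^2$ over
$s_j\le r\le s_{j-1}$ is $8\pi^2+o(1)$, and all but $o(1)$ of it comes from
$F^{\sigma_j}$. On $r\ge s_0$ we have $|F|\le Lr^{-7/4}$, so dominated
convergence applies there. This gives the convergence of measures and, by the
Chern--Weil formula, the value of $c_2(P)$. The same argument at $t=0$, as
$\nu\to0$, gives the claim about the initial energy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{every}]
By a theorem of Taubes \cite{Tindef}, on any closed oriented Riemannian
four-manifold the $SU(2)$-bundles with sufficiently large $c_2$ carry
anti-self-dual connections. Let $A_\infty$ be one with
$c_2=k>\max(0,c_2(P))$. Choose $k-c_2(P)+1$ points where
$F^-_{A_\infty}\ne0$, and take $\sigma=+$ at each. Give one of them an even
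height greater than $n$, and give the others height $1$. The bundle in Theorem
\ref{main} then has the same second Chern number as $P$, so it is isomorphic to
$P$. The growth follows from (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
Reversing orientation if necessary, assume $c_2(P)\ge0$. Apply Theorem
\ref{main} to an anti-self-dual instanton of charge $c_2(P)+1$, with
$\sigma=+$ and height $N$ at one point where its curvature is non-zero.
\end{proof}

\section{The Law of Motion}

It remains to prove Theorem \ref{law}. We use only Sections 2 and 3.

\subsection{A Liouville Theorem}

\begin{lemma}\label{liouville}
Let $\omega$ be a bounded smooth self-dual solution of
$\partial_\tau\omega=-\nabla^*\nabla\omega$ on
$(\RR^4\setminus0)\times(-\infty,0]$, for the fixed connection $B_{y,1}$.
Suppose that $|\nabla\omega|\le C|x|^{-3/2}$ for $|x|\ge1$. Then
$\omega=\Phi_c(\cdot-y)$ for a constant $c$.
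\end{lemma}

\begin{proof}
In the singular gauge the connection form is $O(|x|^{-3})$, so
$|\partial\omega|\le C|x|^{-3/2}$ near infinity. Integrating along rays and
spheres gives
\[
\omega=\sum_lc_l(\tau)\theta^l+O(|x|^{-1/2}),
\]
uniformly in $\tau$. Interior estimates give
$|\partial_\tau\omega|\le C|x|^{-2}$, so $c$ is constant.

Let $u=|\omega-\Phi_c(\cdot-y)|$. By Lemma \ref{response} and Kato's
inequality, $u$ is a subsolution of the heat equation on $\RR^4\setminus0$.
Also $u\le u_0:=C(1+|x|)^{-1/2}$. For $\tau_0<\tau$ and $\delta>0$, the maximum
principle gives
\[
u(\cdot,\tau)\le e^{(\tau-\tau_0)\Delta}u_0+\delta(1+|x|^{-2}).
\]
Let $\delta\to0$ and then $\tau_0\to-\infty$ to obtain $u=0$.
\end{proof}

\subsection{Evolution of the Scale, Centre and Twist}

\begin{proof}[Proof of Theorem \ref{law}]
\emph{Step 1: bounds at all times.} Define $\vartheta_j$ by requiring that the
covariant derivative of $f_j$ along the space-time curve
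$t\mapsto(\lambda_j(t),t)$ be $\operatorname{ad}(\vartheta_j)f_j$. At a given
time, use the parallel trivialisation along the ray which equals $f_j$ at
$r=\lambda_j$. Differentiating \eqref{twist} gives
\begin{equation}\label{hol}
\dot w_j\bar w_j=-\vartheta_j
+\int_{\lambda_j}^{\lambda_{j-1}}\partial_tA(\partial_r)\,dr+\vartheta_{j-1}.
\end{equation}
By Lemma \ref{bubbles}, the map $e_l\mapsto\lambda_j^2(\Omega_j)_{0l}$ has a
uniformly bounded inverse. By \eqref{n2} and Lemma \ref{crude}, for $j\ge1$,
\[
|\vartheta_j|\le
C\lambda_j^2\bigl(|\partial_tF|+|\dot\lambda_j||\nabla F|\bigr)\le CK_j .
\]
Also $|\vartheta_0|\le\|\xi\|_{L^\infty}=o(1)$. In all cases, then,
$\vartheta_{j-1}=o(K_j)$. The integral in \eqref{hol} is $O(K_j)$ by
\eqref{n3}. So $|\dot w_j|\le CK_j$, and $|\dot y_j|\le CK_j$ follows from
\eqref{n2}.

\emph{Step 2: the limit of the small half.} Take any sequence of towers over
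$A_\infty$ and times $t\ge\ell_j$ with $\varepsilon(t)\to0$. It suffices to
prove the remaining claims along a subsequence. We may assume that $y_j\to y$,
$y_{j-1}\to y'$ and $w_j\to w$, and that either $\nu\to0$ or $t\to\infty$. In
both cases $t/\lambda_j^2\to\infty$, because $\lambda_j\le2\hl_j$.

Rescale parabolically about $(p,t)$ by $\lambda_j(t)$, and use the gauge of
Lemma \ref{bubbles} at all times. By \eqref{n2}, the scales $\lambda_j$ and
$\lambda_{j-1}$ change by factors $1+o(1)$ on bounded intervals of rescaled
time. By \eqref{n1} and Lemma \ref{local}, the components of $\omega_j/K_j$ in
a $g$-orthonormal frame are bounded, with all rescaled covariant derivatives,
on compact subsets of $(\RR^4\setminus0)\times(-\infty,0]$. The rescaled
velocity and its derivatives are $O(K_j\lambda_j^2)=o(1)$ there, so the
rescaled flows converge to the static connection $B_{y,1}$.

Hence a subsequence of $\omega_j/K_j$ converges smoothly to a limit $\omega$.
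After rescaling, the right side of the second equation in \eqref{split} is
$O(K_j\lambda_j^2)$, so $\omega$ solves the linear heat equation. It is bounded
by \eqref{n1}, and $|\nabla\omega|\le C|x|^{-3/2}$ for $|x|\ge1$ by \eqref{n3}.
Lemma \ref{liouville} gives $\omega=\Phi_c(\cdot-y)$, with $|c|\le C$. By
\eqref{split} and \eqref{vq}, after pulling back by the dilation,
\begin{equation}\label{vel}
K_j^{-1}\partial_tA\to v_q(\cdot-y)\quad\text{in }
C^\infty_{loc}(\RR^4\setminus0),\qquad q=-2\sum_lc_le_l .
\end{equation}

\emph{Step 3: the scale and centre.} By Lemma \ref{response}, $v_q(\cdot-y)$ is
the sum of $-(\ReH q)\,\partial_\lambda B_{y,\lambda}$ and an infinitesimal
gauge transformation. So it changes the density by
$-(\ReH q)\,\partial_\lambda\mathbf e_{y,\lambda}$. Equation \eqref{moment}
recovers the centre and scale of an exact instanton. Differentiating it in time
and passing to the limit therefore gives
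\begin{equation}\label{xl}
\frac{\dot x_j}{K_j\lambda_j}\to0,\qquad
\frac{\dot\lambda_j}{K_j\lambda_j}\to-\ReH q .
\end{equation}
This proves the claim about $\dot x_j$.

\emph{Step 4: the value of $c$.} Along the ray,
$|B_{y,1}(\partial_r)|\le C|y|(1+|x|)^{-2}$. So parallel transport for
$B_{y,1}$ along any part of the ray is $\mathrm{id}+O(|y|)$, and likewise for
$y'$. Consider the components $(\omega_j)_{0l}/K_j$ in the trivialisation of
Step 1. For large $\Lambda$, \eqref{n3} shows that their values at
$r=\Lambda\lambda_j$ and at $r=\lambda_{j-1}/\Lambda$ differ by
$O(\Lambda^{-1/2})$. Pass to the limit along the sequence, and then let
$\Lambda\to\infty$.

At the inner point we obtain $c_l+O(|y|)$, by Step 2. At the outer point, first
use the parallel trivialisation which equals $f_{j-1}$ at $r=\lambda_{j-1}$.
If $j=1$, Lemma \ref{bodylem} gives the limit $m^1_l$. If $j\ge2$, then
$\omega_j=\Omega_{j-1}$, and Lemma \ref{bubbles} gives $2e_l+O(|y'|)$ in the
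conventions of level $j-1$. This is $m^j_l+O(|y'|)$ in those of level $j$. The
two trivialisations differ by $\operatorname{Ad}_{w_j}$. Hence
$c_l=w\,m^j_l\,\bar w+O(|y|+|y'|)$, and
\begin{equation}\label{qQ}
-\bar qw=2\sum_le_lc_lw=Q_jw+O(|y|+|y'|).
\end{equation}
Taking the inner product with $w$ gives
$-\ReH q=\langle Q_jw,w\rangle+O(|y|+|y'|)$. With \eqref{xl}, this proves
\eqref{law1}.

\emph{Step 5: the twist.} Put $b=\ImH q$. We evaluate \eqref{hol}, replacing
$y$ by $0$ in the explicit limits at the cost of an error $O(|y|)$. Changing
the scale of $B$, or moving along the ray, multiplies $F_B$ by a scalar and
does not change the frame. The variation $d_B\phi_b$ changes $F_B$ by
$[F_B,\phi_b]$. Therefore \eqref{vel} gives
\[
\lim\vartheta_j/K_j=-\phi_b(1)+O(|y|).
\]
Split the integral in \eqref{hol} at $\Lambda\lambda_j$ and
$\lambda_{j-1}/\Lambda$, and divide by $K_j$. Since $v_1(\partial_r)=0$ on the
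ray, the inner part tends to $\phi_b(\Lambda)-\phi_b(1)+O(|y|)$. The error is
uniform in $\Lambda$, because $v_q$ and its derivative are integrable along the
ray. The middle part is $O(\Lambda^{-1/2})$ by \eqref{n3}. The outer part tends
to zero, because at scale $\lambda_{j-1}$ the connections converge smoothly to
a Yang--Mills connection, by Lemmas \ref{bubbles} and \ref{bodylem}. As
$\phi_b(\Lambda)\to b$ and $\vartheta_{j-1}=o(K_j)$, we conclude that
\[
\dot w_j/K_j=bw+O(|y|)+o(1).
\]
Finally $bw=-\bar qw+(\ReH q)w$, so \eqref{law2} follows from \eqref{qQ}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer,
\emph{Self-duality in four-dimensional Riemannian geometry},
Proc. Roy. Soc. London Ser. A \textbf{362} (1978), 425--461.
\bibitem{CDG} C. G. Callan, R. Dashen and D. J. Gross,
\emph{Toward a theory of the strong interactions},
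Phys. Rev. D \textbf{17} (1978), 2717--2763.
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle,
\emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV
and NLS equations}, Rev. Mat. Iberoam. \textbf{27} (2011), 273--302.
\bibitem{DasW} G. Daskalopoulos and R. Wentworth,
\emph{On the blow-up set of the Yang--Mills flow on K\"ahler surfaces},
Math. Z. \textbf{256} (2007), 301--310.
\bibitem{DW} A. Dayaprema and A. Waldron,
\emph{Parabolic gap theorems for the Yang--Mills energy}, arXiv:2412.21050.
\bibitem{dPMW} M. del Pino, M. Musso and J. Wei,
\emph{Existence and stability of infinite time bubble towers in the energy
critical heat equation}, Anal. PDE \textbf{14} (2021), 1557--1598.
\bibitem{DK} S. K. Donaldson and P. B. Kronheimer,
\emph{The Geometry of Four-Manifolds}, Oxford University Press, 1990.
\bibitem{Friedan} D. Friedan,
\emph{A loop of $SU(2)$ gauge fields stable under the Yang--Mills flow},
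arXiv:1008.1189.
\bibitem{Rade} J. R\aa de,
\emph{Decay estimates for Yang--Mills fields: two new proofs},
in Global Analysis in Modern Mathematics, Publish or Perish, 1993, 91--105.
\bibitem{Schlatter} A. Schlatter,
\emph{Long-time behaviour of the Yang--Mills flow in four dimensions},
Ann. Global Anal. Geom. \textbf{15} (1997), 1--25.
\bibitem{SST} A. Schlatter, M. Struwe and A. S. Tahvildar-Zadeh,
\emph{Global existence of the equivariant Yang--Mills heat flow in four space
dimensions}, Amer. J. Math. \textbf{120} (1998), 117--128.
\bibitem{SWZ} Y. Sire, J. Wei and Y. Zheng,
\emph{Infinite time bubbling for the $SU(2)$ Yang--Mills heat flow on
$\RR^4$}, arXiv:2208.13875.
\bibitem{SWZZ} Y. Sire, J. Wei, Y. Zheng and Y. Zhou,
\emph{Global oscillatory solutions for the Yang--Mills heat flow},
arXiv:2601.21017.
\bibitem{Struwe} M. Struwe, \emph{The Yang--Mills flow in four dimensions},
Calc. Var. Partial Differential Equations \textbf{2} (1994), 123--150.
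\bibitem{Tpath} C. H. Taubes, \emph{Path-connected Yang--Mills moduli spaces},
J. Differential Geom. \textbf{19} (1984), 337--392.
\bibitem{Tindef} C. H. Taubes,
\emph{Self-dual connections on 4-manifolds with indefinite intersection
matrix}, J. Differential Geom. \textbf{19} (1984), 517--560.
\bibitem{Tribe} G. Tribe,
\emph{Ruling out infinite-time bubbling under $SO(4)$-equivariant Yang--Mills
flow on $\mathbb S^4\times SU(2)$}, arXiv:2610.13392.
\bibitem{U1} K. Uhlenbeck, \emph{Removable singularities in Yang--Mills
fields}, Comm. Math. Phys. \textbf{83} (1982), 11--29.
\bibitem{U2} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature},
Comm. Math. Phys. \textbf{83} (1982), 31--42.
\bibitem{Wthesis} A. Waldron,
\emph{Self-duality and singularities in the Yang--Mills flow},
PhD thesis, Columbia University, 2014.
\bibitem{W16} A. Waldron,
\emph{Instantons and singularities in the Yang--Mills flow},
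Calc. Var. Partial Differential Equations \textbf{55} (2016); arXiv:1402.3224.
\bibitem{W19} A. Waldron, \emph{Long-time existence for Yang--Mills flow},
Invent. Math. \textbf{217} (2019), 1069--1147.
\bibitem{WY} A. Waldron and H. Yin,
\emph{The Yang--Mills equation near instanton-anti-instanton configurations},
arXiv:2604.15200.
\bibitem{Waz} T. Wa\.zewski,
\emph{Sur un principe topologique de l'examen de l'allure asymptotique des
int\'egrales des \'equations diff\'erentielles ordinaires},
Ann. Soc. Polon. Math. \textbf{20} (1947), 279--313.
\bibitem{Yin} H. Yin,
\emph{On the blow-up of Yang--Mills fields in dimension four},
arXiv:2303.14015.
\end{thebibliography}

\end{document}
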